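\documentclass[10pt]{amsart}
\usepackage[margin=0.8in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Ub{\bar U}
\def\q{\mathfrak{q}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cF{\mathcal{F}}
\def\cY{\mathcal{Y}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\Err{\mathbf{Err}}
\def\yt{\tilde y}
\def\n{\mathbf{n}}
\def\u{\mathbf{u}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Sharp Weak-Strong Uniqueness of Shock Fronts]{Sharp Weak-Strong Uniqueness of Multi-Dimensional Shock Fronts of Gas Dynamics}
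\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the isentropic Euler equations in dimension $d\geq2$, we prove that a smooth shock front is unique and $L^2$ stable among bounded entropy solutions which have a nearby Lipschitz front and attain their downstream trace at the rate $\mathrm{dist}^{1/2}$, provided that $u_-^2-u_+^2<3c_+^2$. No regularity or smallness is required away from the front. \emph{Both the exponent and the bound on the strength are sharp.} For every planar shock and every $\alpha<\frac12$, we construct infinitely many entropy solutions with the same data, a $C^1$ front, and continuous traces attained at the rate $\mathrm{dist}^\alpha$. If $u_-^2-u_+^2>3c_+^2$, we construct such solutions with $\alpha=\frac12$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Shock fronts are the basic discontinuities of compressible flow, and the entropy inequality is meant to single them out. In one space dimension it does so under a mild hypothesis. By the work of DiPerna \cite{DiPerna} and Leger--Vasseur \cite{LV}, a shock of gas dynamics is unique among bounded entropy solutions having strong traces. In several space dimensions, Majda \cite{Majda1,Majda2} constructed shock fronts in a class of piecewise smooth functions, where they are unique. On the other hand, convex integration produces infinitely many bounded entropy solutions from a single planar shock \cite{CDK,KM}.

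The present paper concerns the gap between these two multi-dimensional results: what must be known about an entropy solution \emph{at its front} in order to identify it with the classical shock? The one-dimensional argument does not answer this. It compares the two solutions after shifting the reference shock onto the front of the weak solution, and the resulting boundary term has a good sign. In several dimensions the shift depends on the transverse variables. A corrugated front injects vorticity into the gas, and the boundary term becomes indefinite. Kreiss symmetrizers overcome this for piecewise Lipschitz solutions, but their commutator estimates are not available for solutions which are merely bounded.

We show that the question has a sharp answer, which differs from the one-dimensional one. Strong traces on the front are not enough. The downstream trace must be attained at the rate $\mathrm{dist}^{1/2}$, and this rate suffices up to an explicit critical strength of the shock.

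\subsection{Review of shock fronts for the isentropic Euler system}
Let $x_0=t\in[0,T]$, $x_1=x\in\R$ and $y=(x_2,\dots,x_d)\in\T^{d-1}$, where $\T=\R/2\pi\mathbb Z$. For $U=(\rho,\rho\u)$ the Euler equations read
\begin{equation}\label{euler}
\dv S(U)=\sum_{a=0}^d\partial_aF_a(U)=0,\qquad
S(U)=\begin{pmatrix}\rho&\rho\u^T\\ \rho\u&\rho\u\otimes\u+pI\end{pmatrix},
\end{equation}
where $F_0=U,F_1,\dots,F_d$ are the columns of $S$. We take $p=\rho^\gamma$ with $\gamma>1$, and $c^2=p'(\rho)$. The energy and its flux are
\[
Q_0=\eta=\tfrac12\rho|\u|^2+\tfrac{p}{\gamma-1},\qquad (Q_1,\dots,Q_d)=(\eta+p)\u .
\]
An \emph{entropy solution} is a weak solution with values in a compact convex set $\mathcal K\subset\{\rho>0\}$ which satisfies $\dv Q(U)\leq0$. The initial data are included in both weak formulations.

A \emph{smooth shock} $\Ub$ consists of a smooth front $x=\bar\phi(t,y)$ and classical solutions $\Ub^\pm$ on $\pm(x-\bar\phi)\geq0$, with all derivatives bounded and density bounded below. They satisfy the Rankine--Hugoniot conditions and the Lax conditions
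\[
u_->c_-,\qquad 0<u_+<c_+ ,
\]
where $u_\pm$ are the normal velocities relative to the front. Thus $-$ is the upstream side. We extend $\Ub^\pm$ smoothly to the whole strip, with the same type of bounds. Writing $[f]=f_+-f_-$, we have $[\rho]>0$, the tangential velocity is continuous, and
\begin{equation}\label{RH}
\rho_-u_-=\rho_+u_+,\qquad [p]=u_-u_+[\rho],\qquad u_+(u_--u_+)=[p]/\rho_+<c_+^2 .
\end{equation}
The last inequality is Majda's uniform stability condition, which here holds for every shock. A stronger condition will be decisive:
\begin{equation}\label{E}
u_-^2-u_+^2<3c_+^2\quad\text{at every point of the front.}\tag{$\mathbf E$}
\end{equation}
In terms of $r=\rho_+/\rho_-$ it reads $(1+r)(1-r^{-\gamma})<3\gamma$. This means $r<r_*(\gamma)$, where $r_*(7/5)\approx3.93$ and $r_*(2)\approx5.23$.

\subsection{Assumptions on the weak solution}
\begin{definition}\label{def:front}
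An entropy solution $U$ has a {\bf front of order $\alpha$}, with constant $M$, if there are a Lipschitz function $\phi$ and bounded functions $U^\pm$ on $[0,T]\times\T^{d-1}$ with the following properties.
\begin{itemize}
\item[1)] {\bf (upstream trace)} $U(t,\phi+z,y)\to U^-(t,y)$ in $L^1$ as $z\to0^-$, outside a null set of $z$.
\item[2)] {\bf (downstream trace)} $|U(t,\phi+z,y)-U^+(t,y)|\leq Mz^\alpha$ for almost every $(t,y)$ and $z\in(0,1)$.
\end{itemize}
We put
\[
\psi=\phi-\bar\phi,\qquad W=U-\Ub^\pm\ \text{ on }\pm(x-\phi)>0,\qquad W^\pm=U^\pm-\Ub^\pm|_{x=\phi}.
\]
The front is {\bf $\varepsilon$-close} to that of $\Ub$ if $|\psi|+|W^+|+|W^-|\leq\varepsilon$ almost everywhere.
\end{definition}

No continuity of the traces is assumed. Away from the front, $U$ is any entropy solution. It may be far from $\Ub$ and may contain other shocks, vortex sheets or wild oscillations.

\medskip
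{\bf (Rough statement of the main result)} \ Under \eqref{E}, a smooth shock is the only entropy solution with its data that has a close front of order $\frac12$. For every planar shock this fails at every order below $\frac12$. It fails at order $\frac12$ if the inequality in \eqref{E} is strictly reversed.

\subsection{Previous Works}
Weak-strong uniqueness for Lipschitz solutions follows from the relative entropy method of Dafermos \cite{Dafermos} and DiPerna \cite{DiPerna}. The method also covers planar rarefaction waves in several dimensions \cite{ChenChen,FK}.

\textbf{Shocks in One Dimension.} DiPerna \cite{DiPerna} treated small shocks in a class of $BV$ solutions. Leger and Vasseur \cite{LV} introduced shifts for systems and treated extremal shocks of any size under a strong trace property. The method was developed further in \cite{KV,CKV}, and for piecewise smooth solutions in \cite{Krupa1}. Krupa \cite{Krupa2} recently found a $p$-system, with a non-convex pressure, for which the trace hypothesis cannot be removed.

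\textbf{Multi-Dimensional Shock Fronts.} The theory of Majda \cite{Majda1,Majda2} rests on the estimates of Kreiss \cite{Kreiss}. In the form given by M\'etivier \cite{Metivier} (see also \cite{BS}), its basic $L^2$ estimate requires Lipschitz coefficients on each side of the front. Chen, Cheng, Vasseur and Wang \cite{CCVW} recently proved uniqueness and stability of weak planar shocks among inviscid limits of two-dimensional Navier--Stokes flows with nearly planar data. We know of no earlier weak-strong uniqueness theorem for a curved shock of \eqref{euler} which allows the competitor to be merely bounded away from its front.

\textbf{Non-Uniqueness.} Following De Lellis and Sz\'ekelyhidi \cite{DS}, Chiodaroli, De Lellis and Kreml \cite{CDK} constructed wild solutions from Riemann data. Klingenberg and Markfelder \cite{KM} did so for all data producing a shock. These solutions oscillate with a fixed amplitude throughout a wedge, so they have no strong traces on its sides. Schemes treating the energy flux as an unknown appear in \cite{GK,Mark2}, and oscillations of the density are considered in \cite{Mark1}.

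\section{Main theorems}

\subsection{Uniqueness and stability}
We measure the initial perturbation by
\[
\cD=\|W(0)\|_{L^2(\R\times\T^{d-1})}^2+\|\psi(0)\|_{H^{1/2}(\T^{d-1})}^2 .
\]

\begin{theorem}\label{thm:A}
Let $\Ub$ be a smooth shock on $[0,T]$ satisfying \eqref{E}. There is $\varepsilon=\varepsilon(\Ub,\mathcal K)>0$ with the following property. Let $U$ be an entropy solution with an $\varepsilon$-close front of order $\frac12$, with any constant $M$. Then for every $T'<T$,
\[
\operatorname*{ess\,sup}_{0<t<T'}\|W(t)\|_{L^2}^2+\|\psi\|_{H^1((0,T')\times\T^{d-1})}^2+\sum_\pm\|W^\pm\|_{L^2((0,T')\times\T^{d-1})}^2\leq C(\Ub,\mathcal K,M,T')\,\cD .
\]
In particular, $U=\Ub$ if the initial data and the initial fronts coincide.
\end{theorem}

\begin{corollary}\label{cor}
Let $\Ub$ satisfy \eqref{E}. Let $U$ be an entropy solution with the same initial data and a front of order $\frac12$ whose traces are continuous. If its front and traces coincide with those of $\Ub$ at $t=0$, then $U=\Ub$. In particular, $\Ub$ is unique among entropy solutions that are $C^{1/2}$ on each side of a Lipschitz front issuing from the initial one.
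\end{corollary}

\subsection{Sharpness}
\begin{theorem}\label{thm:B}
Let $d\geq2$, and let $\Ub$ be a planar shock with constant states $U_\pm$. Assume one of the following:
\[
\text{\bf Case A: }\ 0<\alpha<\tfrac12;\qquad\qquad
\text{\bf Case B: }\ \alpha=\tfrac12\ \text{ and }\ u_-^2-u_+^2>3c_+^2 .
\]
For all $\varepsilon,T>0$ there are infinitely many entropy solutions on $[0,T]$ with the initial data of $\Ub$ and an $\varepsilon$-close front of order $\alpha$. The front is $C^1$, the traces are continuous, and both coincide with those of $\Ub$ at $t=0$. Moreover $U=U_-$ ahead of the front and $|U-U_+|\leq\varepsilon$ behind it.
\end{theorem}

\begin{remark}
We do not treat equality in \eqref{E}, and we do not decide uniqueness in $BV$. The solutions of Theorem \ref{thm:B} are only bounded inside a thin layer behind the front. We claim strong traces on the front, not on every Lipschitz hypersurface.
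\end{remark}

\subsection{Ideas of the Proof}
\begin{itemize}
\item \textbf{The extremal nature of the shock.} All characteristics leave the upstream region through the front. Once $\Ub^\pm$ are extended across the front, the upstream estimate closes by itself. Downstream, relative entropy flows in at a rate $\q(\nabla\psi)$, where $\q$ is an indefinite quadratic form.

\item \textbf{The elliptic zone.} Condition \eqref{E} says that $\q$ is negative at all frequencies at which sound propagates away from the front. At the remaining frequencies the adjoint equation has a decaying solution, which we use as a test function. The nonlinear terms enter as a source in divergence form, as in Lighthill's theory \cite{Lighthill}. They are controlled in $L^2(dz/z)$, where $z=x-\phi$, and this produces the exponent $\frac12$. No derivative of $U$ is used.

\item \textbf{A self-sustained corrugation.} A corrugation of slope $\theta$ supplies energy at the rate $\theta^2$. A turbulent layer of thickness $\ell$ and energy density $K$ can hold it in place if $K\gg\theta$ and $\ell$ is comparable to the wavelength. The layer can be built up in time $t$ if $K\ell\ll\theta^2t$. These requirements are compatible with $\sqrt K\leq\ell^\alpha$ for any $\alpha<\frac12$. In Case B, the layer instead drives the front from a distance by sound waves, which the shock returns as sound and vorticity of larger total energy. (For the linear theory of such interactions, see \cite{MW}.) In both cases the layer contains upstream-moving sound, which keeps its energy from being swept away.
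\end{itemize}

\subsection{Remark on constants}
In Sections \ref{sec3} and \ref{sec4}, $C$ and $c_0$ depend only on $\Ub$ and $\mathcal K$, while $C_M$ may also depend on $M$ and $\varepsilon$. None of them depends on the weights $\lambda$ and $\vartheta$ introduced below. The symbol $\|\cdot\|$ is the $L^2$ norm in all the variables of a function. The index $j$ runs over the tangential directions $0,2,\dots,d$, and $s=(t,y)$.

\section{Preparations for the energy estimate}\label{sec3}

\subsection{The boundary form and the elliptic zone}
Let $\bar\nu=\nabla(x-\bar\phi)$ be the space-time conormal. On the front we define
\[
A_a=DF_a(\Ub^+),\qquad N=\sum_a\bar\nu_aA_a,\qquad b(\zeta)=\sum_j\zeta_j[F_j(\Ub)],\qquad
\q(\zeta)=\tfrac12\big(N^{-1}b(\zeta)\big)^*D^2\eta(\Ub^+)\,b(\zeta).
\]
The matrix $N$ is invertible and $D^2\eta\,N$ is symmetric, so $\q$ is a Hermitian form. We use the complex frequencies $\zeta=(\lambda+i\tau,i\omega)$ with $\lambda\geq0$ and $\tau,\omega$ real.

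Fix a point of the front. A Galilean transformation and a rotation make the front stationary with normal $e_1$ at that point, and remove the tangential velocity. We call this the \emph{normal frame}. It preserves $dt$. Hence $\zeta$ becomes a frequency of the same form with the same $\lambda$, plus an imaginary multiple of $\bar\nu$. That multiple does not affect $b$, because $\sum_a\bar\nu_a[F_a]=0$. The form $\q$ changes only by a positive factor.

In this frame, write $\rho,u,c$ for $\rho_+,u_+,c_+$. By \eqref{RH},
\[
b(\zeta)=[\rho]\,(\zeta_0,\,0,\,uu_-\zeta'),\qquad \zeta'=(\zeta_2,\dots,\zeta_d).
\]
In particular $b$ is injective. The solution of $N\,\delta U=b(\zeta)$ has
\[
\delta\rho=-\frac{2u[\rho]\zeta_0}{c^2-u^2},\qquad \rho\,\delta u_1=\frac{c^2+u^2}{c^2-u^2}[\rho]\zeta_0,\qquad \rho\,\delta\u'=u_-[\rho]\zeta'.
\]
Inserting this in $\q=\frac u2\big(\rho|\delta\u|^2+\frac{c^2}\rho|\delta\rho|^2\big)+c^2\operatorname{Re}(\delta\rho\,\overline{\delta u_1})$, we obtain
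\begin{equation}\label{q}
\q(\zeta)=\frac{u[\rho]^2}{2\rho}\Big(u_-^2|\zeta'|^2-\frac{3c^2+u^2}{c^2-u^2}|\zeta_0|^2\Big).
\end{equation}

All these objects depend on $s$ only through the two states and the normal. Assuming \eqref{E}, we continue this dependence smoothly to $t\in\R$, within a compact set of shocks satisfying \eqref{E}, and independently of $t$ for large $|t|$.

\begin{lemma}\label{lem:symbol}
Assume \eqref{E}. There is a smooth row vector $\Theta_z(s,\zeta)$, defined for $z\geq0$ and $\zeta\neq0$, such that
\begin{align}
&(\partial_z\Theta_z)N=\Theta_z\sum_j\zeta_jA_j,\label{adj}\\
&|\partial_s^\alpha\partial_{\tau,\omega}^\beta\Theta_z|\leq C_{\alpha\beta}|\zeta|^{-|\beta|}e^{-c_0z|\zeta|}\quad\text{for all multi-indices }\alpha,\beta,\label{symb}\\
&\q(\zeta)+2c_0|\zeta|^2\leq C|\Theta_0b(\zeta)|^2.\label{pos}
\end{align}
\end{lemma}

\begin{proof}
Work in the normal frame. By \eqref{q} and \eqref{E}, the set $\{\q\geq0,\ \zeta\ne0\}$ is contained in the open cone
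\[
\mathcal Z=\big\{|\zeta_0|^2<(c^2-u^2)|\omega|^2\big\}.
\]
On $\mathcal Z$ the number $\zeta_0^2+(c^2-u^2)|\omega|^2$ has positive real part. Let $\Omega$ be its principal square root, and put
\[
\mu=\frac{u\zeta_0+c\,\Omega}{c^2-u^2},\qquad l=(-\zeta_0-2u\mu,\ \mu,\ i\omega).
\]
Then $\operatorname{Re}\mu>0$ and $(\zeta_0+u\mu)^2=c^2(\mu^2-|\omega|^2)$.

Apply $\mu N+\sum_j\zeta_jA_j$ to a vector $\delta U$, and write $\sigma=\zeta_0+u\mu$ and $\xi=(\mu,i\omega)$. The mass component is $m=\sigma\delta\rho+\rho\,\xi\cdot\delta\u$. The momentum component is $m\u+\rho\sigma\delta\u+c^2\xi\,\delta\rho$. Pairing with $l$ gives $(c^2\xi\cdot\xi-\sigma^2)\delta\rho=0$. Hence $l(\mu N+\sum_j\zeta_jA_j)=0$.

Next, with $X=\zeta_0/\Omega$,
\[
l\,b(\zeta)=-[\rho]\big(\zeta_0^2+2u\mu\zeta_0+uu_-|\omega|^2\big)
=-\frac{[\rho]\,\Omega^2}{c^2-u^2}\Big((c^2+u^2-uu_-)X^2+2ucX+uu_-\Big).
\]
The three coefficients are positive by \eqref{RH}, so both roots have negative real part. Since $\operatorname{Re}\Omega\operatorname{Im}\Omega=\lambda\tau$, we have $\operatorname{Re}X\geq0$. Thus $l\,b\neq0$ on $\mathcal Z$.

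Returning to the original frame multiplies $\mu$ by a positive factor and adds an imaginary number to it. The resulting $\mu$ and $l$ are smooth in $(s,\zeta)$ and homogeneous of degree one. Choose a smooth $\chi(s,\zeta)$, homogeneous of degree zero, supported in $\mathcal Z$ and equal to $1$ on $\{\q\geq0\}$. Then $\Theta_z=\chi e^{-z\mu}l/|\zeta|$ satisfies \eqref{adj} and \eqref{symb}. Finally $\Theta_0b\neq0$ wherever $\q\geq0$, and \eqref{pos} follows by compactness.
\end{proof}

\subsection{Estimates for Poisson operators}
For $\lambda\geq1$ we quantize symbols on the right:
\[
\widehat{\Op(a)f}(\tau,\omega)=\int_{\R\times\T^{d-1}}e^{-i(t\tau+y\cdot\omega)}a(s,\zeta)f(s)\,ds .
\]
Let $\nabla^\lambda=(\partial^\lambda_j)_j=(\partial_t+\lambda,\nabla_y)$. Then $\Op(a)\partial_j^\lambda=\Op(\zeta_ja-\partial_ja)$ exactly.

We use the standard calculus with a parameter \cite[Appendix C]{BS}. Symbols of order zero act on $L^2$, uniformly in $\lambda$. Products and adjoints of operators correspond to those of symbols, up to terms one order lower. A symbol of order two bounded below by $2c_0|\zeta|^2$ gives a quadratic form bounded below by $c_0\|\nabla^\lambda\cdot\|^2$ for large $\lambda$ (G\aa rding's inequality). With \eqref{pos}, this gives, for $\lambda$ large and $\Psi\in H^1$,
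\begin{equation}\label{garding}
\int\q(\nabla^\lambda\Psi)\,ds+c_0\|\nabla^\lambda\Psi\|^2\leq C\|\Op(\Theta_0)b(\nabla^\lambda\Psi)\|^2 .
\end{equation}

\begin{lemma}\label{lem:poisson}
Let $a_z$ satisfy \eqref{symb}. For functions $f(s,z)$ and $f_0(y,z)$,
\begin{gather*}
\Big\|\int_0^\infty\Op(a_z)f\,dz\Big\|\leq C\lambda^{-1/2}\|f\|,\qquad
\Big\|\int_0^\infty\Op(|\zeta|a_z)f\,dz\Big\|\leq C\|z^{-1/2}f\|,\\
\Big\|\int_0^\infty\Op(a_z)(\delta_{t=0}f_0)\,dz\Big\|\leq C\|f_0\|.
\end{gather*}
\end{lemma}

\begin{proof}
Decompose the output smoothly into shells $|\zeta|\sim R$, where $R\gtrsim\lambda$ is dyadic. On such a shell $\Op(a_z)$ has norm at most $Ce^{-cRz}$, where $c$ denotes a positive constant. By Cauchy--Schwarz, the squares of the first two expressions are bounded by constants times
\[
\sum_RR^{-1}\|f\|^2\lesssim\lambda^{-1}\|f\|^2,\qquad
\sum_R\int_0^\infty Re^{-cRz}\|f(z)\|^2dz\lesssim\int_0^\infty\|f(z)\|^2\frac{dz}z .
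\]
For the third, fix $\tau$ and use $L^2$ boundedness in $y$ alone. Since $|\tau|\lesssim R$ on the shell, the square is bounded by a constant times
\[
\sum_RR\Big(\int_0^\infty e^{-cRz}\|f_0(z)\|dz\Big)^2\lesssim\int_0^\infty\sum_R(Rz)^{1/2}e^{-cRz}\|f_0(z)\|^2dz\lesssim\|f_0\|^2 .\qedhere
\]
\end{proof}

\section{Energy estimate and the proof of Theorem \ref{thm:A}}\label{sec4}

We may assume $\cD<\infty$. Put
\[
z=x-\phi,\qquad \nu=\nabla z,\qquad F_\nu=\sum_a\nu_aF_a,\qquad \beta=|\nabla\psi|+|W^-|+|\psi|.
\]
The relative entropy current is
\[
q_a(U;V)=Q_a(U)-Q_a(V)-D\eta(V)\big(F_a(U)-F_a(V)\big),\qquad q_\nu=\sum_a\nu_aq_a .
\]
We have $q_0\approx|U-V|^2$ and $|q_a|\leq Cq_0$.

Let $\vartheta(t)$ be a Lipschitz function on $[0,T]$ with $\vartheta(T)=0$. For $\lambda\geq1$ put $\vartheta_\lambda=\vartheta'+\lambda\vartheta$, and collect the error terms in
\[
\cB=\|\vartheta W\|^2+\|\vartheta\psi\|^2+\lambda^{-1}\|\vartheta_\lambda W\|^2+\|\vartheta_\lambda\psi\|^2+\lambda^2\vartheta(0)^2\cD .
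\]

\subsection{The jump conditions}
Since the traces are strong, $F_\nu(U^+)=F_\nu(U^-)$ almost everywhere. Subtracting the jump condition of $\Ub$, we find at $x=\phi$
\begin{equation}\label{jump}
F_\nu(U^+)-F_\nu(\Ub^+)=b(\nabla\psi)+O\big((1+|\nabla\psi|)(|W^-|+|\psi|)\big).
\end{equation}
The left side is $O((1+|\nabla\psi|)|W^+|)$ and $b$ is injective. Hence $|\nabla\psi|\leq C\varepsilon$ if $\varepsilon$ is small. The left side is then $NW^++O(\varepsilon|W^+|)$, so that $|W^+|\leq C\beta\leq C\varepsilon$. Taylor expansion gives
\begin{equation}\label{flux}
\begin{cases}
q_\nu(U^+;\Ub^+)\leq\q(\nabla\psi)+C\varepsilon|\nabla\psi|^2+C\varepsilon^{-1}(|W^-|^2+\psi^2),\\
q_\nu(U^-;\Ub^-)\geq c_0|W^-|^2 .
\end{cases}
\end{equation}
The second inequality holds because $u_->c_-$.

\subsection{The relative entropy inequalities}
For smooth $V$, the usual computation \cite{Dafermos} gives
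\[
\dv q(U;V)\leq C|U-V|^2+C|\dv S(V)|^2 .
\]
On $\pm z>0$ we take $V=\Ub^\pm$. The residual $\dv S(\Ub^\pm)$ vanishes there except between the two fronts, where it is $O(|\psi|)$.

Let $E^\pm(t)=\int_{\pm z>0}q_0(U;\Ub^\pm)\,dx\,dy$. These are bounded functions, as one sees by inserting a weight $e^{-\delta|x|}$, applying Gronwall's inequality and letting $\delta\to0$. Testing with $\vartheta^2$ times a cut-off in $z$, we obtain
\begin{equation}\label{rel}
-\int_0^T(\vartheta^2)'E^\pm dt\leq\vartheta(0)^2E^\pm(0)\pm\int\vartheta^2q_\nu(U^\pm;\Ub^\pm)\,ds+C\big(\|\vartheta W\|^2+\|\vartheta\psi\|^2\big).
\end{equation}
Note that $-(\vartheta^2)'\geq\lambda\vartheta^2-\lambda^{-1}\vartheta_\lambda^2$. We use \eqref{flux} first upstream and then downstream:
\begin{equation}\label{energy}
\|\vartheta W^-\|^2\leq C\cB,\qquad
c_0\lambda\|\vartheta W\|^2\leq\int\vartheta^2\q(\nabla\psi)\,ds+C\varepsilon\|\vartheta\nabla\psi\|^2+C_M\cB .
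\end{equation}

\subsection{The estimate in the elliptic zone}
From now on, functions multiplied by $\vartheta$ or $\vartheta_\lambda$ are extended by zero outside $0<t<T$.

\begin{proposition}\label{prop:ell}
We have $\|\Op(\Theta_0)(\vartheta\,b(\nabla\psi))\|^2\leq C\varepsilon^2\|\vartheta\nabla\psi\|^2+C_M\cB$.
\end{proposition}

\begin{proof}
Use the coordinates $(s,z)$ with $z>0$. Put $\cF_a=F_a(U)-F_a(\Ub^+)$ and $\cF_\nu=\sum_a\nu_a\cF_a$. The change of variables is bi-Lipschitz with unit Jacobian, so
\[
\partial_z\cF_\nu+\sum_j\partial_j\cF_j=-\dv S(\Ub^+),\qquad \cF_0=W .
\]
Define $r_j=\cF_j-A_jN^{-1}\cF_\nu$. Then $r_j=B_jW$, where
\[
B_j(s,z)=\int_0^1\big(DF_j-A_jN^{-1}DF_\nu\big)(\Ub^++\theta W)\,d\theta .
\]
This matrix vanishes at $z=0$ if $W^+$, $\psi$ and $\nabla\psi$ vanish. Hence $|B_j(s,0)|\leq C\beta$. By Definition \ref{def:front}, both $W$ and $B_j$ differ from their values at $z=0$ by at most $C_Mz^{1/2}$. Writing
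\[
r_j(z)-r_j(0)=\big(B_j(z)-B_j(0)\big)W(z)+B_j(0)\big(W(z)-W^+\big),
\]
we obtain the key bounds
\begin{equation}\label{key}
|r_j(s,0)|\leq C\varepsilon\beta,\qquad |r_j(s,z)-r_j(s,0)|\leq C_Mz^{1/2}\big(|W(s,z)|+\beta\big).
\end{equation}

Let $0\leq\kappa(z)\leq1$ be smooth, supported in $[0,\delta]$, with $\kappa(0)=1$ and $\delta<1$. Then
\[
\partial_z(\kappa\vartheta\cF_\nu)+\sum_j\partial_j^\lambda(\kappa\vartheta\cF_j)=f+\delta_{t=0}f_0,
\]
where $f=\kappa'\vartheta\cF_\nu+\kappa\vartheta_\lambda W-\kappa\vartheta\dv S(\Ub^+)$ and $f_0=\kappa\vartheta(0)W(0)$. For each fixed frequency, test this equation with the smooth function $e^{-i(t\tau+y\cdot\omega)}\Theta_z(s,\zeta)$. By \eqref{adj} the principal terms cancel, leaving
\begin{equation}\label{green}
-\Op(\Theta_0)\big(\vartheta\cF_\nu|_{z=0}\big)=\int_0^\infty\Big\{\Op(\Theta_z)(f+\delta_{t=0}f_0)+\sum_j\Op(\partial_j\Theta_z)(\kappa\vartheta\cF_j)-\sum_j\Op(\zeta_j\Theta_z)(\kappa\vartheta r_j)\Big\}dz .
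\end{equation}
By Lemma \ref{lem:poisson}, the terms not containing $r_j$ are bounded by $C_\delta\cB^{1/2}$.

In the last term we split $r_j=r_j(0)+(r_j(z)-r_j(0))$. The symbol $\int_0^\infty\kappa\,\zeta_j\Theta_z\,dz$ has order zero, uniformly in $\delta$. So the first part contributes at most $C\varepsilon\|\vartheta\beta\|$. By Lemma \ref{lem:poisson} and \eqref{key}, the second part contributes at most
\[
C\big\|z^{-1/2}\kappa\vartheta\,(r_j(z)-r_j(0))\big\|\leq C_M\big(\|\vartheta W\|+\delta^{1/2}\|\vartheta\beta\|\big).
\]
Fix $\delta$ so that $C_M\delta^{1/2}\leq\varepsilon$. Finally, use \eqref{jump} on the left of \eqref{green}, and use the first bound in \eqref{energy} for $W^-$.
\end{proof}

\subsection{The closing of the estimate}
Let $\Psi=\vartheta\psi$ for $t>0$. Extend it to $t<0$ with $H^1$ norm there at most $C|\vartheta(0)|\,\|\psi(0)\|_{H^{1/2}}$. Then
\[
\|\nabla^\lambda\Psi-\vartheta\nabla\psi\|^2\leq C\cB,\qquad\|\nabla^\lambda\Psi\|\geq\lambda\|\vartheta\psi\| .
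\]
Therefore \eqref{garding} and Proposition \ref{prop:ell} give
\[
\int\vartheta^2\q(\nabla\psi)\,ds+\frac{c_0}8\big(\|\vartheta\nabla\psi\|^2+\lambda^2\|\vartheta\psi\|^2\big)\leq C\varepsilon^2\|\vartheta\nabla\psi\|^2+C_M\cB .
\]
Add this to \eqref{energy}. The indefinite term cancels. We now fix $\varepsilon$, independently of $M$, so that the terms $C\varepsilon\|\vartheta\nabla\psi\|^2$ are absorbed. For $\lambda\geq\lambda_0(M)$ the first two terms of $\cB$ are absorbed as well, and
\begin{equation}\label{main}
\lambda\|\vartheta W\|^2+\lambda^2\|\vartheta\psi\|^2+\|\vartheta\beta\|^2\leq C_M\big(\lambda^{-1}\|\vartheta_\lambda W\|^2+\|\vartheta_\lambda\psi\|^2+\lambda^2\vartheta(0)^2\cD\big).
\end{equation}

It remains to choose $\vartheta$. For a large integer $m$, put
\[
\varpi=(T-t)^m,\qquad\Lambda=\frac m{T-t},\qquad\varsigma=\sqrt m\,\log\frac T{T-t}.
\]
Take $g\in C_c^\infty(-1,1)$ with $\sum_ig(\cdot-i)^2=1$. For $i\geq0$, let $\vartheta_i=\varpi\,g(\varsigma-i)$ and $\lambda_i=\frac mTe^{i/\sqrt m}$. On the support of $\vartheta_i$ we have
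\[
|\lambda_i-\Lambda|\leq Cm^{-1/2}\Lambda,\qquad|\vartheta_i'+\lambda_i\vartheta_i|\leq Cm^{-1/2}\Lambda\varpi .
\]
Only $\vartheta_0$ is nonzero at $t=0$. Summing \eqref{main} over $i$ yields
\[
\|\Lambda^{1/2}\varpi W\|^2+\|\Lambda\varpi\psi\|^2+\|\varpi\beta\|^2\leq\frac{C_M}m\big(\|\Lambda^{1/2}\varpi W\|^2+\|\Lambda\varpi\psi\|^2\big)+C(M,m)\cD .
\]
All the terms are finite, and the bracket is absorbed for large $m$. This bounds $W$, $\psi$, $\nabla\psi$ and $W^\pm$ in $L^2$ on $(0,T')$. The supremum in time follows from \eqref{rel}, by letting $\vartheta^2$ tend to the indicator function of $[0,t]$. Theorem \ref{thm:A} is proved.

\begin{proof}[Proof of Corollary \ref{cor}]
Let $[0,t_0]$ be the maximal interval on which $\psi$ and $W^\pm$ vanish. If $t_0<T$, continuity makes the front $\varepsilon$-close on a larger interval. Theorem \ref{thm:A} applies there with the same $\varepsilon$ and with $\cD=0$, which contradicts maximality. Hence $t_0=T$, and Theorem \ref{thm:A} gives $W=0$.
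\end{proof}

\section{Convex integration with shear and sound waves}\label{sec5}

We turn to Theorem \ref{thm:B}. It suffices to take $d=2$, since planar flows are also solutions in higher dimensions. We use the normal frame, so the front of $\Ub$ is $x=0$ and $\u_\pm=u_\pm e_1$. As before, $\rho,u,c$ without subscripts refer to $U_+$.

\subsection{Potentials and defects}
We consider fields $Y=(S,q)$, where $S$ is a symmetric $3\times3$ matrix and $q\in\R^3$. Put
\[
\cY(U)=\big(S(U),q(U;U_+)\big),\qquad U(Y)=Se_0,\qquad D(Y)=Y-\cY(U(Y)).
\]
The \emph{defect} $D(Y)$ is a triple $(R,e,J)$. Here $R$ is the spatial block of the matrix part, and $(e,J)\in\R\times\R^2$ is the vector part.

Let $\mathbb W$ be the space of all triples if $\gamma\neq2$, and the hyperplane $e=\frac12\tr R$ if $\gamma=2$. For $\gamma=2$ we have $\eta=\frac12(S^{11}+S^{22})$. Hence there is a linear function $\mathfrak l$ such that $q_0(U;U_+)-\mathfrak l(S(U))$ is constant, and adding a field with $q_0=\mathfrak l(S)$ keeps the defect in $\mathbb W$. For $\gamma\neq2$ we set $\mathfrak l=0$ and impose no such constraint.

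For a constant vector $v$, let
\[
\Pi_v(\xi)=(v\cdot\xi)I-v\xi^T,\qquad\cP_vH=\Pi_v(\nabla)\,H\,\Pi_v(\nabla)^T ,
\]
where all derivatives act on the symmetric matrix field $H$. Since $\xi^T\Pi_v(\xi)=0$, the field $\cP_vH$ is symmetric and divergence free. Moreover,
\begin{equation}\label{pot}
\cP_vH=\partial_v^2H\ \text{ if }\dv H=0,\qquad \Pi_v(\xi)\,G\,\Pi_v(\xi)^T=G\ \text{ if }G\xi=0,\ v\cdot\xi=1 .
\end{equation}

\begin{lemma}\label{lem:waves}
For $U$ near $U_+$ there are smooth vectors $r_i(U)$ and covectors $\xi_i(U)$, $1\leq i\leq8$, such that $\xi_i$ has unit spatial part and $(D\cY(U)r_i)\,\xi_i=0$. The triples $D_i=\frac12D^2\cY(U_+)(r_i,r_i)$ span $\mathbb W$. A combination of them with positive coefficients equals $D_*=(R_*,1,0)$, where $R_*$ is diagonal and positive definite.
\end{lemma}

\begin{proof}
For a unit vector $\n$, consider the following waves.
\begin{itemize}
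\item The shear wave: $\delta\rho=0$, $\delta\u\parallel\n$, and $\xi=(-\u\cdot\n^\perp,\n^\perp)$.
\item The sound wave: $\rho\,\delta\u=c\,\delta\rho\,\n$, and $\xi=(-\u\cdot\n-c,\n)$.
\end{itemize}
In both cases $\sum_a\xi_aDF_a\,r=0$. The same then holds for $q$, because $Dq_a=(D\eta(U)-D\eta(U_+))DF_a$. At $U_+$, the quadratic terms of $\cY$ are
\[
R=\rho\,\delta\u\otimes\delta\u+\tfrac12p''\delta\rho^2I,\qquad e=\tfrac12\rho|\delta\u|^2+\tfrac{c^2}{2\rho}\delta\rho^2,\qquad J=e\,\u_++c^2\delta\rho\,\delta\u .
\]
With the normalization $e=1$, the two waves give
\[
(2\n\otimes\n,\ 1,\ \u_+)\qquad\text{and}\qquad\big(\n\otimes\n+\tfrac{\gamma-1}2I,\ 1,\ \u_++c\n\big).
\]
Take the shear waves with $\n=e_1,e_2,(e_1\pm e_2)/\sqrt2$, and the sound waves with $\n=\pm e_1,\pm e_2$. Differences of shear waves give all trace-free $R$. Differences of opposite sound waves give all $J$. The averages of the two families are $(I,1,\u_+)$ and $(\frac\gamma2I,1,\u_+)$. So the span is $\mathbb W$.

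Give each of the eight waves the weight $\frac18(1-\frac uc)>0$, and add the weight $\frac uc$ to the sound wave with $\n=-e_1$. The result has $e=1$, $J=0$, and a diagonal positive definite $R$.
\end{proof}

\subsection{The iteration}
We call a function \emph{piecewise continuous} on an open set if it is continuous on an open subset of full measure. The next lemma is a version of the standard lamination lemma (compare \cite{MS}).

\begin{lemma}\label{lem:two}
Let $Y_1=(S_1,q_1)$ satisfy $Y_1\xi=0$, where $\xi$ has unit spatial part. Let $O$ be a ball and $\epsilon>0$. There is a bounded divergence-free field $Z$, vanishing outside $O$ and piecewise continuous in $O$, which is within $\epsilon$ of $\{Y_1,-Y_1\}$ almost everywhere in $O$. If $Y_1$ satisfies $q_0=\mathfrak l(S)$, then so does $Z$.
\end{lemma}

\begin{proof}
Let $v$ be the spatial part of $\xi$, viewed as a space-time vector. For a scalar function $h$, define $\mathcal Lh=(S,q)$ by
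\[
S=\partial_v\cP_v(hS_1),\qquad q=\Pi_v(\nabla)\Big(\partial_v^2h\,q_1+\big(\mathfrak l(\cP_v(hS_1))-\mathfrak l(S_1)\partial_v^2h\big)e_0\Big).
\]
This is a homogeneous operator of order three with divergence-free values. Its symbol at $\xi$ is $Y_1$, by \eqref{pot}. It respects the constraint, since the time component of $\Pi_v(\nabla)a$ is $\partial_va_0$.

For $\theta\in[-1,1]$, let $h_\theta$ be a periodic $W^{3,\infty}$ function whose third derivative is a step function with values in $\{1-\theta,-1-\theta\}$. Given a ball, let $0\leq\chi\leq1$ be a cut-off supported in it and equal to $1$ on half of its volume. At the space-time point $X$,
\[
\theta Y_1+\mathcal L\big(\Lambda^{-3}\chi\,h_\theta(\Lambda\xi\cdot X)\big)
\]
is within $O(1/\Lambda)$ of the segment $[-Y_1,Y_1]$. It equals $\pm Y_1$ almost everywhere in the interior of $\{\chi=1\}$.

Apply this in $O$ with $\theta=0$. Cover the unfinished half, up to a null set, by disjoint balls on which the field is continuous and nearly constant, and repeat in each ball with the appropriate $\theta$. At the $m$-th round we allow an additional error $2^{-m}\epsilon$. Almost every point is modified only finitely often, and the limit is $Z$.
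\end{proof}

The following proposition is proved by an iteration in the manner of Nash \cite{Nash}.

\begin{proposition}\label{prop:ci}
There are $\delta,C>0$ with the following property. Let $Y$ and $k>0$ be continuous on a bounded open set $O$, and assume
\[
D(Y)\in\mathbb W,\qquad|U(Y)-U_+|+k\leq\delta,\qquad|D(Y)-kD_*|\leq\delta k .
\]
Then there is a measurable $U$ such that $|U-U(Y)|\leq C\sqrt k$ in $O$, and $\mathbf 1_O(\cY(U)-Y)$ is divergence free in the whole space-time.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:waves}, there are linear functions $\alpha_i$ on $\mathbb W$ with $D=\sum_i\alpha_i(D)D_i$ and $\alpha_i(D_*)>0$. Fix $\delta_0>0$ such that $\alpha_i(D-\frac14D_*)>0$ whenever $|D-D_*|\leq\delta_0$.

\emph{One stage.} Let $Y$ be piecewise continuous, with $D(Y)\in\mathbb W$, $|D(Y)-kD_*|\leq\delta_0k$ and $|U(Y)-U_+|+\sqrt k\leq\delta_1$. Write
\[
D(Y)-\tfrac14kD_*=\sum_{i=1}^8a_i^2D_i,\qquad0<a_i\leq C\sqrt k .
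\]
Starting from $Y^0=Y$, we construct $Y^1,\dots,Y^8$. Cover $O$, up to a null set, by disjoint balls on which $Y^{i-1}$, $a_i$ and $k$ are continuous and oscillate by less than $\inf k^2$. On each ball add the field of Lemma \ref{lem:two}, with $\epsilon=\inf k^2$ and with $Y_1=a_iD\cY(U^{i-1})r_i(U^{i-1})$ evaluated at the center. Here $U^{i-1}=U(Y^{i-1})$. Almost everywhere,
\[
Y^i=Y^{i-1}\pm a_iD\cY(U^{i-1})r_i+O(k^2),\qquad U^i=U^{i-1}\pm a_ir_i+O(k^2).
\]
By Taylor expansion, for either sign,
\[
D(Y^i)=D(Y^{i-1})-a_i^2D_i+O(\delta_1k).
\]
Fix $\delta_1$ small in terms of $\delta_0$. Then $Y^8$ is piecewise continuous, $D(Y^8)\in\mathbb W$, and
\[
|D(Y^8)-\tfrac14kD_*|\leq\tfrac14\delta_0k,\qquad|Y^8-Y|\leq C\sqrt k .
\]
The difference $Y^8-Y$, extended by zero, is a bounded sum of divergence-free fields. It is therefore divergence free.

\emph{Conclusion.} Repeat the stage with $k/4$, $k/16$, and so on. The increments are bounded by $C2^{-m}\sqrt k$. If $\delta$ is small, the condition involving $\delta_1$ therefore persists. The fields converge in $L^\infty$, and the limit has zero defect.
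\end{proof}

\section{Construction of the corrugated shock and the proof of Theorem \ref{thm:B}}\label{sec6}

We construct a field $Y=(S,q)$ with $\dv S=0$ and $\dv q\leq0$. Its defect will vanish outside a layer behind the front and will satisfy the hypotheses of Proposition \ref{prop:ci} inside. Throughout, $0<t<T_0$ with $T_0$ small, and $S_\pm=S(U_\pm)$.

\subsection{The parameters}
Fix an integer $n\geq7$. In Case A we also require $n-1\geq2\alpha(n+3)$. The slope and wavelength of the corrugation are
\[
\theta=t^n,\qquad h=t^{n+3}.
\]
The thickness and energy density of the layer are
\[
(\ell,K)=(t^{n+3},\,t^{n-1})\ \text{ in Case A},\qquad(\ell,K)=(t^{n+1},\,t^{n+1})\ \text{ in Case B}.
\]
In both cases,
\begin{equation}\label{scales}
K\ell=t^2\theta^2,\qquad\theta h/\ell=tK\leq\theta,\qquad1\leq\ell/h\leq t^{-2},\qquad K\leq t^{n-1}.
\end{equation}
In Case A put $\sigma=0$. In Case B choose $\sigma$ with $\sigma^2$ slightly larger than $c^2-u^2$. By \eqref{q}, in both cases
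\begin{equation}\label{gain}
\q(\sigma,1)>0 .
\end{equation}

We decompose $N^{-1}b(\sigma,1)=\sum_iw_i$ and choose real numbers $\beta_i$ as follows. In Case A there is a single term, with $\beta_1=0$. In Case B the polynomial
\[
(\sigma+u\beta)\big((\sigma+u\beta)^2-c^2(1+\beta^2)\big)
\]
is a nonzero multiple of $\det(\sigma I+A_2+\beta N)$. It has three distinct real roots $\beta_i$, because $\sigma^2>c^2-u^2$. We take $w_i\in\ker(\sigma I+A_2+\beta_iN)$.

Finally, regard $R_*$ as a $3\times3$ matrix with zero first row and column, and put
\[
G=R_*-DS(U_+)N^{-1}R_*e_1 .
\]
Then $Ge_1=0$, and $G$ is diagonal because $R_*$ is.

\subsection{The front}
Let $\yt=y+\sigma t$ and $\Lambda_m=2^{m(n+3)}$. Take $\kappa\in C_c^\infty(\frac12,2)$ with $\sum_m\kappa(2^mt)^2=1$. Define
\[
\phi=\phi_0(t)+\theta\sum_{m\geq0}\kappa(2^mt)\frac{\sin(\Lambda_m\yt)}{\Lambda_m},\qquad\phi_0=\frac{G^{00}}{6[\rho]}K\ell,\qquad g=\partial_{\yt}\phi .
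\]
We use the coordinates $(t,z,\yt)$ with $z=x-\phi$; they have unit Jacobian. The \emph{layer} is the set $0<z<\ell$.

For a power $f$ of $t$, we write $\cO(f)$ for a smooth function such that it, and each of its iterated derivatives under $t\partial_t$, $h\partial_z$ and $h\partial_{\yt}$, is bounded by a constant times $f$. A Cartesian derivative maps $\cO(f)$ to $\cO(f/h)$. We have $\phi=\cO(K\ell)\subset\cO(h)$, so the class is unchanged if $x$ is used in place of $z$.

At time $t$, all functions below have a period at most $Ch$ in $\yt$. Hence the zero-mean antiderivative in $\yt$ gains a factor $h$. The mean of $g$ is zero, the mean of $g^2$ is $\theta^2/2$, and the Cartesian gradient of $\phi$ is $g\,(\sigma,1)+\cO(\theta^2)$.

Let $U^+(t,\yt)$ be the solution near $U_+$ of the jump condition $(S(U^+)-S_-)\nu=0$, where $\nu=\nabla z$. By the implicit function theorem,
\begin{equation}\label{trace}
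U^+=U_++g\,N^{-1}b(\sigma,1)+\cO(\theta^2).
\end{equation}
Put
\[
k=K\,\frac z\ell\Big(1-\frac z\ell\Big).
\]
We write $\Err$ for a function in $\cO(tK)$ which is also bounded by $Ctk$.

\subsection{Mass and momentum}
We write $\cP_x=\cP_{e_1}$ and $\cP_y=\cP_{e_2}$. The field $\cP_xH$ depends only on the tangential block $H^{\rm tan}=(H^{jj'})_{j,j'\in\{0,2\}}$, and
\[
(\cP_xH)^{jj'}=\partial_x^2H^{jj'},\qquad(\cP_xH)^{j1}=-\sum_{j'}\partial_x\partial_{j'}H^{jj'},\qquad(\cP_xH)^{11}=\sum_{j,j'}\partial_j\partial_{j'}H^{jj'} .
\]

\smallskip\noindent{\bf Step 1. The flow near the front.} Define
\[
V=U^++\sum_i\big(g(t,\yt+\beta_iz)-g(t,\yt)\big)w_i,\qquad H^0=\int_0^z(z-z')\big(S(V)-S_-\big)dz' .
\]
By \eqref{trace}, $V=U_++\sum_ig(t,\yt+\beta_iz)w_i+\cO(\theta^2)$. In Case A, $\dv S(V)=\cO(\theta/h)$. In Case B the linear part solves the linearized equations to leading order, so $\dv S(V)=\cO(\theta^2/h+\theta/t)=\cO(t^{n-3})$. In both cases
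\[
\frac\ell h\dv S(V)=\cO(tK/\ell).
\]

Let $S'=S_-+\cP_xH^0-S(V)$. Its tangential block is zero. It vanishes at $z=0$, by \eqref{pot} and the jump condition. Moreover $\dv S'=-\dv S(V)$. We integrate this in $x$, first for $S'^{j1}$ and then for $S'^{11}$; the second step costs a factor $\ell/h$. The result is
\begin{equation}\label{inner}
S_-+\cP_xH^0=S(V)+z\,\cO(tK/\ell).
\end{equation}

\smallskip\noindent{\bf Step 2. The flow behind the layer.} Let $H_0(t)=-\frac1{12}K\ell^2G$. Let $U_{\rm out}(t,x)$, for $x\geq0$, be the right-moving acoustic simple wave entering the state $U_+$, with boundary values determined by
\[
S^{11}(U_{\rm out}(t,0))=S_+^{11}+\partial_t^2H_0^{00}(t).
\]
This equation is solvable because $dS^{11}/d\rho=(u+c)^2\neq0$ along the wave curve. The method of characteristics gives a classical solution for small $T_0$. It equals $U_+$ for $x\geq(u+c)t$, and $|U_{\rm out}-U_+|\leq CK\ell^2/t^2$ everywhere. For $0\leq x\leq2\ell$ we have $U_{\rm out}-U_+=\cO(K\ell^2/t^2)$.

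Let $H_1(t)$ be the diagonal tangential matrix with
\[
H_1^{00}=-\int_0^t\big(S^{01}(U_{\rm out}(t',0))-S_+^{01}\big)dt'=\cO(K\ell^2/t),\qquad H_1^{22}=\tfrac16K\ell\,G^{22}-\phi_0[p],
\]
and put
\[
H_{\rm out}=H_0+xH_1+\int_0^x(x-x')\big(S(U_{\rm out})-S_-\big)dx' .
\]
Then $S_-+\cP_xH_{\rm out}=S(U_{\rm out})$. Indeed, both sides are divergence free, have the same tangential block, and agree at $x=0$.

\smallskip\noindent{\bf Step 3. The turbulent pressure.} Put
\[
\Gamma_{\rm in}(r)=\frac{r^3}6-\frac{r^4}{12},\qquad\Gamma_{\rm ex}(r)=\Gamma_{\rm in}(r)-\frac r6+\frac1{12}.
\]
Both have second derivative $r(1-r)$. The first vanishes to third order at $r=0$, and the second at $r=1$. Define
\[
H_{\rm in}=H^0+K\ell^2\Gamma_{\rm in}(z/\ell)G,\qquad H_{\rm ex}=H_{\rm out}+K\ell^2\Gamma_{\rm ex}(z/\ell)G,
\]
and $S_{\rm in}=S_-+\cP_xH_{\rm in}$, $S_{\rm ex}=S_-+\cP_xH_{\rm ex}$.

We use $S_{\rm in}$ for $0\leq z\leq\frac45\ell$ and $S_{\rm ex}$ for $\frac15\ell\leq z\leq\ell$. On these ranges $|\Gamma|+|\Gamma'|\leq Cr(1-r)$. The Cartesian Hessian of $K\ell^2\Gamma(z/\ell)$ is therefore $k\,e_1\otimes e_1+\Err$, because the other terms carry one of the factors $\theta$, $\theta\ell/h$ or $\ell/t$. By \eqref{pot} and \eqref{inner},
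\begin{equation}\label{inex}
S_{\rm in}=S(V)+kG+\Err,\qquad S_{\rm ex}=S(U_{\rm out})+kG+\Err .
\end{equation}

\smallskip\noindent{\bf Step 4. The gluing.} Work in the strip $\frac14\ell<x<\frac34\ell$, and take means in $y$ at fixed $(t,x)$. We have
\[
H_{\rm in}-H_{\rm ex}=\tfrac12(z^2-x^2)(S_+-S_-)+K\ell\Big(\frac z6-\frac\ell{12}\Big)G-H_0-xH_1+I+\cO(K\ell^4/t^2),
\]
where $I=\int_0^z(z-z')(S(V)-S_+)dz'=\cO(\theta\ell^2)$.

At fixed $z$, the mean of $I$ is $\cO(\theta^2\ell^2)$. Replacing $z$ by $x$ changes $I$ by $\cO(\theta\ell^2K\ell/h)$. The mean of $\frac12(z^2-x^2)$ is $-x\phi_0+\cO(K^2\ell^2)$. Our choices of $\phi_0$, $H_0$ and $H_1^{22}$ cancel all the terms of size $K\ell^2$ in the tangential block. By \eqref{scales}, the mean $\bar H$ of $(H_{\rm in}-H_{\rm ex})^{\rm tan}$ therefore satisfies
\[
\bar H=\cO(t^{n-2}K\ell^2).
\]
Let $\tilde S$ be the zero-mean part of $S_{\rm in}-S_{\rm ex}$. It is divergence free, and $\tilde S=\cO(\theta)$ by \eqref{inex} and \eqref{scales}.

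Fix a smooth nonincreasing $\chi$, equal to $1$ on $(-\infty,\frac13]$ and to $0$ on $[\frac23,\infty)$. In the strip, with $\chi=\chi(x/\ell)$, define
\[
S=S_{\rm ex}+\cP_x(\chi\bar H)+\cP_y\big(\chi\,\partial_y^{-2}\tilde S\big).
\]
By \eqref{pot}, this equals $S_{\rm in}$ for $x<\ell/3$ and $S_{\rm ex}$ for $x>2\ell/3$. We continue $S$ by $S_{\rm in}$ and $S_{\rm ex}$ to the two edges of the layer. We set $S=S_-$ for $z<0$ and $S=S(U_{\rm out})$ for $z>\ell$. The field is continuous at $z=\ell$ and has the trace $S(U^+)$ at $z=0^+$. Hence $\dv S=0$ for $0<t<T_0$.

The terms in which $\chi$ is differentiated are $\cO(t^{n-6}K)$ for $\bar H$ and $\cO(\theta h/\ell)$ for $\tilde S$. Both are $\cO(tK)$. With $V_\chi=\chi V+(1-\chi)U_{\rm out}$, we conclude that throughout the layer
\[
S=S(V_\chi)+kG+\Err .
\]
Let $\hat U=Se_0$ and $R=S-S(\hat U)$. The derivative at $S_+$ of the map $S\mapsto R$ sends $G$ to $R_*$. Therefore
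\begin{equation}\label{R}
\hat U-U_+=\cO(\theta+K),\qquad|\hat U-V_\chi|\leq Ck,\qquad R=kR_*+\Err .
\end{equation}

\subsection{The entropy inequality}
In the layer, put $e=\tr R/\tr R_*=k+\Err$. When $\gamma=2$ we have $\tr R_*=2$, so this choice places the defect in $\mathbb W$. With $\partial_t$ and $\partial_{\yt}$ denoting coordinate vector fields of $(t,z,\yt)$, let
\[
\hat q=q(\hat U;U_+)+e\,\partial_t+\sigma k\,\partial_{\yt}.
\]
In Cartesian components, $\hat q-q(\hat U;U_+)=(e,0,0)+O(tk)$. Since $\dv S(\hat U)=-\dv R$, and $k$ does not depend on $\yt$,
\[
\dv\hat q=\partial_te-\big(D\eta(\hat U)-D\eta(U_+)\big)\dv R=O\Big(\frac Kt+\frac{(\theta+K)K}h\Big)=O(tK/\ell).
\]

Let $\Delta(t,\yt)=\int_0^\ell\dv\hat q\,dz$, and let $\bar\Delta(t)$ be its mean. Then $\bar\Delta$ is the mean of
\[
\hat q\cdot\nu|_{z=\ell}-\hat q\cdot\nu|_{z=0}+\int_0^\ell\partial_t\hat q_0\,dz .
\]
The first term is $O(K^2\ell^4/t^4)=O(t\theta^2)$. By \eqref{trace}, $\hat q\cdot\nu|_{z=0}=g^2\q(\sigma,1)+O(\theta^3)$. Since $\hat q_0=\cO(K)$, the integral is $O(K\ell/t)=O(t\theta^2)$. Thus, by \eqref{gain},
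\begin{equation}\label{budget}
\bar\Delta=-\tfrac12\theta^2\q(\sigma,1)+O(t\theta^2)<0 .
\end{equation}
In words, the corrugated front supplies more energy than the layer stores.

Now, with $\chi$ and $\chi'$ evaluated at $z/\ell$, define $q=\hat q+J^z\partial_z+J^{\yt}\partial_{\yt}$, where
\[
J^z=(1-\chi)\Delta-\int_0^z\dv\hat q\,dz',\qquad J^{\yt}=\ell^{-1}\chi'\,\partial_{\yt}^{-1}(\Delta-\bar\Delta).
\]
Both corrections are $O(tk)$. By \eqref{budget},
\[
\dv q=-\ell^{-1}\chi'\bar\Delta\leq0\quad\text{in the layer.}
\]

Outside the layer, let $q$ be the relative entropy current of $U_-$ or of $U_{\rm out}$, with respect to $U_+$. Then $q$ is continuous at $z=\ell$. At $z=0$, the jump of $q\cdot\nu$ equals that of $Q\cdot\nu$ between $U_-$ and $U^+$. It is negative, because the Lax shock $\Ub$ strictly dissipates energy and $U^+$, $\nu$ are close to $U_+$, $e_1$.

Finally, set $Y=(S,q)$ for $t>0$ and $Y=\cY(\Ub)$ for $t\leq0$. The field is bounded and differs from $\cY(\Ub)$ only where $|x|\leq Ct$, so no contribution arises on $t=0$. We have obtained
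\[
\dv S=0,\qquad\dv q\leq0\qquad\text{on }\{t<T_0\}.
\]

\subsection{The solution}
The defect of $Y$ vanishes outside the layer. In the layer it belongs to $\mathbb W$ and equals $kD_*+O(tk)$. For small $T_0$, Proposition \ref{prop:ci} gives $U$ in the layer with $|U-\hat U|\leq C\sqrt k$. Put $U=U(Y)$ elsewhere.

Then $\dv S(U)=0$ and $\dv q(U;U_+)\leq0$ on $\{t<T_0\}$. The latter is equivalent to $\dv Q(U)\leq0$. Since $U=\Ub$ for $t<0$, it is an entropy solution with the initial data of $\Ub$.

It remains to check the order of the front. For $0<z<1$, by \eqref{R} and the definitions of $V$ and $U_{\rm out}$,
\[
|U-U^+|\leq C\theta\min(1,z/h)+C\sqrt{Kz/\ell}\;\mathbf 1_{z<\ell}.
\]
The first term is at most $Cz^{1/2}$, because $\theta\leq h^{1/2}$. In Case B the second term is at most $Cz^{1/2}$, because $K=\ell$. In Case A it is at most $CK^{1/2}\ell^{-\alpha}z^\alpha\leq Cz^\alpha$, by the choice of $n$. So the front has order $\alpha$.

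Since $\nabla\phi=O(t^n)$, the front is $C^1$ and the traces are continuous, including at $t=0$. Behind the front $|U-U_+|\leq Ct^{(n-1)/2}$, so all the required smallness holds for small $T_0$.

The front of $U$ is corrugated for every $t\in(0,T_0)$, and $U$ jumps across it by an amount close to $|U_+-U_-|$. Hence $U(t)\neq\Ub$ for almost every such $t$. Given $T>0$, the translates $U(t-t_0,\cdot)$ with $\max(0,T-T_0)\leq t_0<T$ are therefore distinct entropy solutions on $[0,T]$ with all the stated properties. This proves Theorem \ref{thm:B}.

\end{document}
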